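\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title[Superrigidity relative to a covariance map $\eta$]{Semicircular systems relative to a covariance map $\eta$:\\ rigid relations and superrigid II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
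\maketitle

\begin{abstract}
We show that the II$_1$ factor generated by an abelian algebra $B$ and a semicircular system of covariance $\eta$ determines both $B$ and the bimodule of $\eta$, for a class of covariance maps with singular kernel. Every isomorphism onto another semicircular algebra over a maximal abelian base is, up to an inner automorphism, linear in the generators. The class contains the spherical means of small radius on every closed connected Riemannian manifold of dimension at least two. We obtain strongly solid factors with trivial fundamental group that remember their number of semicircular generators, and others that remember a Riemannian manifold up to isometry. The proof uses the relations between $B$ and the semicircular variables as a source of rigidity, in place of property (T), commutants or normalizers.
\end{abstract}

\section*{Introduction}

Voiculescu's semicircular systems have an analogue over any finite von Neumann algebra $(B,\tau)$, studied by Speicher \cite{Sp98} and Shlyakhtenko \cite{S99}. Its law is prescribed by a $\tau$-symmetric covariance map $\eta_{ij}(b)=E_B(S_ibS_j)$. The algebra generated by $B$ and the $S_i$ depends only on the symmetric Hilbert bimodule $K$ spanned by the $BS_iB$, and we write it $\Gamma(B,K)$. The basic problem is to decide when two such algebras are isomorphic.

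A general covariance differs from the scalar one in that it imposes relations between $B$ and the $S_i$. Dabrowski \cite{Dab15} constructed algebras of analytic functions that encode these relations, and proved that variables of finite Fisher information relative to $\eta$ satisfy no others. His aim was to extend the isomorphisms given by free transport \cite{GS14} to all covariance maps; see \cite{DGS21} for conditional expectations. We show here that for many covariance maps the relations are strong enough to solve the isomorphism problem completely.

Without relations, much is forgotten. If $B$ is diffuse and abelian and $\eta_{ij}=\delta_{ij}\tau$, one gets a free group factor, and by \cite{OAI26} not even the number of variables is an invariant. For singular covariances, free entropy distinguishes $\Gamma(B,K)$ from the free group factors \cite{HS11,Ha18}. Finer invariants are known in the presence of eigenvectors, which give $B$ a large normalizer or commutant. This is the situation in Raum's work on free Bogoljubov crossed products \cite{Ra14} and, for type III factors and for flows, in \cite{HSV19,KS20}. When $B$ is abelian and $K$ is mixing these tools are unavailable. The factor is then strongly solid and $B$ is a singular maximal abelian subalgebra, by Houdayer and Shlyakhtenko \cite{HS11} and Krogager and Vaes \cite{KV19}. We know of no earlier way to locate $B$ inside such a factor.

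Let $B=L^\infty(X,m)$, where $X$ is a compact doubling metric space, and let $\eta(f)(x)=\int f\,d\nu_x$. We assume that the measures $\nu_x$ are atomless and essentially pairwise singular, that their supports move at a definite speed with $x$, and that $\eta$ spreads out small sets (Definitions \ref{DefThin} and \ref{DefSep}). Our main result, Theorem \ref{Main}, compares a factor $\Gamma(B,K)$ of this kind with an arbitrary factor $\Gamma(A,H)$, where $A$ is abelian and $H$ has an atomless kernel. \emph{If $\Gamma(B,K)\simeq\Gamma(A,H)^t$, then $t=1$, and after a unitary conjugation the isomorphism is induced by an isomorphism of $(B,K)$ onto $(A,H)$.}

The model case is the mean over spheres of a small radius $r$ in a closed connected Riemannian manifold. The factor generated by $B$ and $n$ free semicircular variables of this covariance is strongly solid, has trivial fundamental group, and determines $n$ and, for a given manifold, $r$. With several radii it determines the manifold up to isometry (Theorem \ref{Manifolds}). The main result also applies to a family of mixing free Bogoljubov crossed products $L(\F_\infty)\rtimes\Z$ of \cite{HS11}, although these have the Haagerup property.

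The proof has two independent parts. The first belongs to Popa's deformation/rigidity theory \cite{Po06a,Po06b}. We use only the simplest relations, $pSq=0$ for projections $p,q\in B$. If a deformation of free type nearly fixes $S$ and scatters the points of $X$, it also scatters the support of $S$ and breaks these relations. It must therefore converge uniformly on the unit ball of $B$ (Theorem \ref{Uniform}). No regularity of the isomorphism is available, so the estimates have to be uniform over all finite partitions of $X$. We get this uniformity from the Cotlar identity of Mei and Ricard \cite{MR17}. The second part shows that an embedding which preserves the base is linear (Theorem \ref{Linear}). It starts from the row and column decomposition of free variables, familiar from Haagerup and Pisier \cite{HP93}, and turns it into an equality between mutually singular measures on triples of points. We do not treat all singular kernels, nor non-commutative algebras $B$.

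Section 1 fixes the notation, states our conditions on covariance maps, and proves the facts about free products that we need. Sections 2.1 and 2.2 establish the rigidity of the base algebra, and Section 2.3 the linearity theorem. Section 3.1 combines them, and Sections 3.2 and 3.3 contain the applications.

\section{Preliminaries}

All von Neumann algebras carry a faithful normal tracial state $\tau$ and, ultrapowers excepted, have separable predual. Corners carry the normalized trace and embeddings preserve traces. Inner products are linear in the first variable. We write $P\prec_MQ$ for Popa's intertwining relation \cite[Section 2]{Po06b}: the space $1_PL^2(M)1_Q$ contains a non-zero $P$-$Q$ sub-bimodule of finite right $Q$-dimension.

\subsection{Semicircular systems}\label{Semi}
We refer to \cite{S99} and \cite[Section 3]{KV19}. A \emph{symmetric bimodule} over $B$ is a separable Hilbert $B$-bimodule $K$ with an antiunitary involution $J$ such that $J(a\xi b)=b^*(J\xi)a^*$. A vector $\xi\in K$ that is left and right bounded (we say \emph{bounded}) gives a creation operator $\ell(\xi)$ on the Fock space $\bigoplus_{k\geq0}K^{\otimes_Bk}$, and we put
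$$S(\xi)=S_K(\xi)=\ell(\xi)+\ell(J\xi)^*.$$
The algebra $\Gamma(B,K)$ is generated by $B$ and these operators. The vacuum $\Omega$ is a separating trace vector, so the Fock space is $L^2(\Gamma(B,K))$, and $J$ extends to $x\Omega\mapsto x^*\Omega$. Every elementary tensor of bounded vectors is $W\Omega$ for some $W\in\Gamma(B,K)$.

An \emph{isomorphism} $(\Delta,T):(B,K)\to(A,H)$ consists of a trace preserving isomorphism $\Delta:B\to A$ and a unitary $T:K\to H$ with $TJ=JT$ and $T(a\xi b)=\Delta(a)(T\xi)\Delta(b)$. It induces an isomorphism $\Gamma(\Delta,T)$ that extends $\Delta$ and sends $S_K(\xi)$ to $S_H(T\xi)$.

We have $\Gamma(B,K_1\oplus K_2)=\Gamma(B,K_1)*_B\Gamma(B,K_2)$. For $A\subset M$, a system of $n$ semicircular variables over $M$ with covariance $\delta_{ij}E_A$ generates, with $M$, the algebra $M*_A(A\mathbin{\bar\otimes}L(\F_n))$.

\subsection{Covariance maps on abelian algebras}
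Let $B=L^\infty(X,m)$, with $(X,m)$ a standard probability space. A vector $\xi$ in a $B$-bimodule has a \emph{spectral measure} $\mu_\xi$ on $X\times X$, given by $\langle a\xi b,\xi\rangle=\int a(x)b(y)\,d\mu_\xi$. A tensor product over $B$ carries three commuting actions of $B$, on the left, in the middle and on the right. If $\zeta$ is bounded, $\mu_\zeta=\int\alpha_z\otimes\delta_z\,dm(z)$ and $\mu_\omega=\int\delta_z\otimes\beta_z\,dm(z)$, then the spectral measure of $\zeta\otimes_B\omega$ for these three actions is
\begin{equation}\label{Three}
\int\alpha_z\otimes\delta_z\otimes\beta_z\,dm(z).
\end{equation}

\begin{definition}\label{DefThin}
A \emph{kernel} of a symmetric bimodule $K\neq0$ is a Borel family $(\nu_x)_{x\in X}$ of finite measures on $X$ such that $\nu=\int\delta_x\otimes\nu_x\,dm(x)$ is finite and flip invariant, and its null sets are the common null sets of the $\mu_\xi$, $\xi\in K$. We say that $K$ is
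\begin{enumerate}
\item \emph{ergodic} if every $f\in B$ with $f(x)=f(y)$ $\nu$-almost everywhere is constant;
\item \emph{atomless} if it has a kernel in which no $\nu_x$ has an atom;
\item \emph{thin} if it has such a kernel for which, in addition, every $\nu_x$ is singular to $\nu_{x'}$ for all but countably many $x'$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Masa}
Let $K$ be atomless and $N=\Gamma(B,K)$. Then $K^{\otimes_Bk}$ is atomless for all $k\geq1$, and $B$ is maximal abelian in $N$. Every partial isometry $v\in N$ with $v^*v,vv^*\in B$ and $vBv^*=Bvv^*$ belongs to $B$. If $K$ is ergodic, $N$ is a II$_1$ factor.
\end{lemma}
\begin{proof}
In \eqref{Three}, the law of the last variable given the first is a mixture of the $\beta_z$, and a mixture of atomless measures is atomless. This gives the first claim by induction. Hence a vector of $L^2(N)$ whose spectral measure is carried by the graph of a Borel map lies in $L^2(B)$. This applies to $B'\cap N$ and to $v$. Finally, $f\in B$ commutes with all the $S(\xi)$ exactly when $f(x)=f(y)$ $\nu$-almost everywhere.
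\end{proof}

By a \emph{Markov kernel} we will mean a Borel family $(\nu_x)$ of \emph{atomless} probability measures such that $\nu=\int\delta_x\otimes\nu_x\,dm(x)$ is flip invariant. Both marginals of $\nu$ are then $m$, and $m$ is atomless. The covariance map $\eta(f)(x)=\int f\,d\nu_x$ has bimodule $K_\nu=L^2(X\times X,\nu)$, with $J\xi(x,y)=\overline{\xi(y,x)}$.

\begin{definition}\label{DefSep}
Let $(X,d)$ be a compact metric space that is doubling, i.e.\ every ball is covered by a bounded number of balls of half the radius. A Markov kernel on $(X,m)$ is \emph{separated} if there is $c\in(0,1]$ such that
$$\nu_x\{y: d(y,\supp\nu_{x'})\geq c\,d(x,x')\}\geq c\qquad\text{for all }x,x'\in X.$$
It is \emph{expanding} if $\nu(U\times U)/m(U)\to0$ as $m(U)\to0$.
\end{definition}

If $\eta$ is compact on $L^2(X,m)$, the kernel is expanding, since $m(U)^{-1/2}1_U\to0$ weakly as $m(U)\to0$. In that case $K_\nu$ is also mixing in the sense of \cite{KV19}, as one checks on the vectors $f(x)g(y)$.

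\begin{lemma}\label{Split}
Let $(\nu_x)$ be a Markov kernel and $\delta>0$. There is a partition of $X\times X$ into flip invariant Borel sets $\Sigma_1,\dots,\Sigma_n$ such that $\|S(1_{\Sigma_i})\|\leq\delta$ for all $i$.
\end{lemma}
\begin{proof}
View $X$ as a Borel subset of $[0,1]$. The function $y\mapsto\nu_x([0,y])$ is uniformly distributed under $\nu_x$. Put $j(x,y)=\lceil l\,\nu_x([0,y])\rceil$ and partition $X\times X$ according to the unordered pair $\{j(x,y),j(y,x)\}$. The section at $x$ of each piece has $\nu_x$-measure at most $2/l$. Thus $\|S(1_{\Sigma_i})\|\leq2\sqrt{2/l}$, and we take $l$ large.
\end{proof}

\subsection{Approximately free extensions}
Fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

\begin{definition}
An inclusion $N\subset\widetilde N$ is \emph{approximately free} if there is an embedding $\iota:\widetilde N\to(N*L(\F_\infty))^{\mathcal U}$, equal to the diagonal embedding on $N$, such that $E_{N^{\mathcal U}}\circ\iota=E_N$.
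\end{definition}

This property passes to intermediate algebras. The next lemma combines two standard arguments: approximation of an amenable amalgam, as in \cite{BDJ08}, and Voiculescu's compression of semicircular systems \cite{Vo90}.

\begin{lemma}\label{ApproxFree}
Let $M$ be a II$_1$ factor, $A\subset M$ an amenable subalgebra and $q\in M$ a non-zero projection. If $\widetilde M$ is $M*_A(A\mathbin{\bar\otimes}L(\F_2))$ or $M*_AM$, then $qMq\subset q\widetilde Mq$ is approximately free.
\end{lemma}
\begin{proof}
The first algebra contains the second as $M\vee uMu^*$, with $u$ a generator of $\F_2$, so we treat the first. By \cite{C76}, $A$ is generated by an increasing sequence of finite dimensional unital subalgebras $A_k$. Let $(e^z_{ij})$ be matrix units of $A_k$, where $z$ runs over its minimal central projections, and let $(S_l)$ be free semicircular generators of $L(\F_\infty)$. The elements
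$$S_l^{(k)}=\sum_z\tau(z)^{-1/2}\sum_{i,j}e^z_{ij}S_le^z_{ji}\in M*L(\F_\infty),\qquad l=1,2,$$
form a semicircular system over $M$ of covariance $\delta_{ll'}E_{A_k}$, and have norm at most $2$. Their $M$-valued moments are finite sums of nested expressions in $E_{A_k}$. These converge in $\|\cdot\|_2$ to the same expressions in $E_A$. So $M$ and the sequences $(S_l^{(k)})_k$ generate a copy of $\widetilde M$ in $(M*L(\F_\infty))^{\mathcal U}$, on which $E_{M^{\mathcal U}}$ is $E_M$.

It remains to embed $q(M*L(\F_\infty))q$ into $qMq*L(\F_\infty)$, identically on $qMq$. Take partial isometries $v_1=q,v_2,\dots,v_r\in M$ with $e_j=v_j^*v_j\leq q$ and $\sum v_jv_j^*=1$. The corner is generated by $qMq$ and the $v_j^*S_lv_k$. This semicircular system over $qMq$ has the same covariance as $(\tau(q)^{1/2}e_jc^l_{jk}e_k)$, where the $(c^l_{jk})_{j,k}$ are self-adjoint matrices of free circular and semicircular variables, free from $qMq$. This gives the embedding.
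\end{proof}

\subsection{First and last letters in free products}
Let $\M=N_0*_BN_1*_B\cdots*_BN_n$, and let $\mathcal A\subset\M$ be the $*$-algebra spanned by $B$ and the reduced words. Let $L_i$ (resp.\ $R_i$) be the orthogonal projection of $L^2(\M)$ onto the closed span of the reduced words that begin (resp.\ end) in $N_i\ominus B$. These projections are $B$-bimodular, commute with each other and preserve $\mathcal A$. The $L_i$ are mutually orthogonal, and $(L_ix)^*=R_i(x^*)$.

The identity \eqref{Cotlar} below is a form of the Cotlar identity of \cite{MR17}. We include its proof.

\begin{lemma}\label{LFour}
For $x\in\mathcal A$ we have $\|L_ix\|_4\leq3\|x\|_4$ and $(\sum_i\|L_ix\|_4^4)^{1/4}\leq2\|x\|$. The same holds for the $R_i$.
\end{lemma}
\begin{proof}
Write $L=L_i$, $R=R_i$, $a=Lx$ and $b=x-a$. Let each of $u,v$ be a reduced word or an element of $B$. After reduction, each term of $uv^*$ lies in $B$, or begins in the algebra where $u$ begins, or ends in the algebra where $v$ begins. Therefore
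$$(1-L)(1-R)(aa^*)=E_B(aa^*),\qquad(1-L)R(ab^*)=L(1-R)(ba^*)=LR(bb^*)=0.$$
Since $xa^*+ax^*-xx^*=aa^*-bb^*$, we obtain
\begin{equation}\label{Cotlar}
aa^*=E_B(aa^*)+L(xa^*)+R(ax^*)-LR(xx^*).
\end{equation}
As $L$ is a left $B$-modular projection, $0\leq E_B(aa^*)\leq E_B(xx^*)$. Taking $2$-norms in \eqref{Cotlar} gives $\|a\|_4^2\leq2\|x\|_4^2+2\|x\|_4\|a\|_4$, whence the first bound. If $\|x\|\leq1$, then $\|E_B(aa^*)\|_2\leq\|a\|_2$, and \eqref{Cotlar} gives
$$\|L_ix\|_4^2\leq3\|L_ix\|_2+\|L_i(xx^*)\|_2.$$
The $\ell^2$-norm in $i$ of the right side is at most $4$. The bounds for $R_i$ follow by taking adjoints.
\end{proof}

\begin{lemma}\label{Last}
Let $s_i\in N_i\ominus B$, $1\leq i\leq n$, have norm at most $\delta$. For all $g,h$ in the unit ball of $\M$,
$$\sum_{i=1}^n\big\|R_i(gs_ih)-(g-R_ig)\,s_i\,E_B(h)\big\|_2^2\leq(23\delta)^2.$$
\end{lemma}
\begin{proof}
By Kaplansky's theorem we may assume $g,h\in\mathcal A$. Put $g_i=R_ig$ and $h_i=L_ih+(1-L_i)R_ih$. Then $h-h_i$ is the sum of $E_B(h)$ and of reduced words that neither begin nor end in $N_i$. No reduction occurs in $(g-g_i)s_i(h-h_i)$, so its image under $R_i$ is $(g-g_i)s_iE_B(h)$. The $i$-th vector to estimate is thus $R_i(g_is_ih+gs_ih_i-g_is_ih_i)$, and its norm is at most
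$$\delta\,(\|g_i\|_2+\|h_i\|_2+\|g_i\|_4\|h_i\|_4).$$
By orthogonality, $\sum\|g_i\|_2^2\leq1$ and $\sum\|h_i\|_2^2\leq2$. By Lemma \ref{LFour}, $\|h_i\|_4\leq\|L_ih\|_4+4\|R_ih\|_4$, and the sequences $(\|g_i\|_4)$ and $(\|h_i\|_4)$ have $\ell^4$-norms at most $2$ and $10$. Finally $1+\sqrt2+20\leq23$.
\end{proof}

\section{Rigidity coming from relations}

\subsection{Deformed relations}\label{Deformed}
In Sections 2.1 and 2.2, $(\nu_x)$ is a Markov kernel on $(X,m)$, $B=L^\infty(X,m)$, and $N=\Gamma(B,K_\nu\oplus K')$ for an arbitrary symmetric bimodule $K'$. Given $\delta>0$, take $\Sigma_1,\dots,\Sigma_n$ as in Lemma \ref{Split} and put $s_i=S(1_{\Sigma_i})$. Thus $s_i=s_i^*$, $\|s_i\|\leq\delta$, and
$$\tau(as_ibs_i)=\int_{\Sigma_i}a(x)b(y)\,d\nu(x,y),\qquad a,b\in B.$$
The point of the next inequality is that its error term does not depend on the number of projections.

\begin{proposition}\label{Key}
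Let $N\subset\widetilde N$ be approximately free. Let $(p'_a)$ and $(q'_b)$ be finite partitions of unity into projections of $\widetilde N$, and let $(q_b)$ be one in $B$, indexed like $(q'_b)$. Put $\sigma=\sum_bE_B(q'_b)q_b$. For every set $F$ of pairs $(a,b)$,
$$\Big(\sum_{(a,b)\in F}\int E_B(p'_a)(x)\,\sigma(y)^2q_b(y)\,d\nu\Big)^{1/2}\leq\Big(\sum_{i}\sum_{(a,b)\in F}\|p'_as_iq'_b\|_2^2\Big)^{1/2}+24\delta.$$
\end{proposition}
\begin{proof}
Lift $(\iota(p'_a))$ and $(\iota(q'_b))$ to sequences of partitions of unity in $\M=N*L(\F_\infty)$. Since $E_{B^{\mathcal U}}\circ\iota=E_B$, the expectations onto $B$ of the lifts converge in $\|\cdot\|_2$ along $\mathcal U$ to $E_B(p'_a)$ and $E_B(q'_b)$. Both sides pass to the limit, so we may assume $\widetilde N=\M$. We have $\M=N_0*_B\cdots*_BN_n$, with $N_0=\Gamma(B,K')*L(\F_\infty)$ and $N_i=\Gamma(B,L^2(\Sigma_i,\nu))\ni s_i$.

The element $w=\sum_bq'_bq_b$ satisfies $w^*w=\sum_bq_bq'_bq_b\leq1$ and $E_B(w)=\sigma$. Apply Lemma \ref{Last} to $h=w$ and $g=\sum_a\pm p'_a$, and average over the signs. Since the vectors in that lemma are linear in $g$, we obtain
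$$\sum_{i,a,b}\|R_i(p'_as_iw)q_b-u_{iab}\|_2^2\leq(23\delta)^2,\qquad\text{where }u_{iab}=(p'_a-R_ip'_a)s_i\sigma q_b.$$
Now $R_i(p'_as_iw)q_b=R_i(p'_as_iq'_bq_b)$ has norm at most $\|p'_as_iq'_b\|_2$. Hence
\begin{equation}\label{Middle}
\Big(\sum_i\sum_{(a,b)\in F}\|u_{iab}\|_2^2\Big)^{1/2}\leq\Big(\sum_i\sum_{(a,b)\in F}\|p'_as_iq'_b\|_2^2\Big)^{1/2}+23\delta.
\end{equation}

Multiplication identifies $(1-R_i)L^2(\M)\otimes_BL^2(N_i)$ with $L^2(\M)$. As $R_i$ is a right $B$-modular projection, $E_B(|p'_a-R_ip'_a|^2)=E_B(p'_a)-E_B(|R_ip'_a|^2)$. Therefore
$$\|u_{iab}\|_2^2=\int_{\Sigma_i}\big[E_B(p'_a)-E_B(|R_ip'_a|^2)\big](x)\,\sigma(y)^2q_b(y)\,d\nu.$$
The first marginal of $\nu|_{\Sigma_i}$ has density $E_B(s_i^2)\leq\delta^2$, and $0\leq\sigma\leq1$. So the subtracted terms, summed over all $i,a,b$, contribute at most $\delta^2\sum_{i,a}\|R_ip'_a\|_2^2\leq\delta^2$. With \eqref{Middle} this gives the result.
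\end{proof}

Let $\theta:N\to\widetilde N$ be a unital embedding. The left action of $B$ and the right action of $\theta(B)$ on $L^2(\widetilde N)$ commute. So there is a probability measure $\kappa=\int\delta_x\otimes\kappa_x\,dm(x)$, with both marginals $m$, such that
$$\tau(a\theta(b))=\int a(x)b(x')\,d\kappa(x,x').$$
We have $E_B(\theta(b))(x)=\int b\,d\kappa_x$ and
\begin{equation}\label{Displacement}
\|\theta(b)-b\|_2^2=\int|b(x)-b(x')|^2\,d\kappa.
\end{equation}
Let $\Prob$ be the law of $(x,x',y)$, where $x$ has law $m$ and, given $x$, the points $x'$ and $y$ are independent with laws $\kappa_x$ and $\nu_x$. For a finite Borel partition of $X$, we write $Q(y)$ for the cell containing $y$.

\begin{corollary}\label{Forbidden}
If $N\subset\widetilde N$ is approximately free, then for every finite Borel partition of $X$,
$$\int_{\{\nu_{x'}(Q(y))=0\}}\kappa_y(Q(y))^2\,d\Prob\leq\varepsilon^2,\qquad\text{where }\varepsilon=\Big(\sum_i\|\theta(s_i)-s_i\|_2^2\Big)^{1/2}+24\delta.$$
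\end{corollary}
\begin{proof}
Let $(Q_b)$ be the partition. Let $(P_a)$ be the partition generated by the sets $Z_b=\{x':\nu_{x'}(Q_b)=0\}$, and $F=\{(a,b):P_a\subset Z_b\}$. Write $p_a,q_b$ for the indicator functions. For $(a,b)\in F$ we have $\nu(P_a\times Q_b)=0$, and hence the relation $p_as_iq_b=0$. Applying $\theta$ to it gives
$$\sum_{(a,b)\in F}\|\theta(p_a)s_i\theta(q_b)\|_2^2=\sum_{(a,b)\in F}\|\theta(p_a)(s_i-\theta(s_i))\theta(q_b)\|_2^2\leq\|s_i-\theta(s_i)\|_2^2.$$
Now use Proposition \ref{Key} with $p'_a=\theta(p_a)$ and $q'_b=\theta(q_b)$, for which $\sigma(y)=\kappa_y(Q(y))$.
\end{proof}

\subsection{Uniform convergence on the base algebra}
We now choose the partition according to $\theta$, at the scale where $\kappa$ moves points.

\begin{theorem}\label{Uniform}
Assume that $(\nu_x)$ is separated and expanding. Let $N\subset\widetilde N$ be approximately free, and let $\theta_j:N\to\widetilde N$ be unital embeddings with $\|\theta_j(x)-x\|_2\to0$ for all $x\in N$. Assume that each $E_B\circ\theta_j|_B$ is a positive operator on the Hilbert space $L^2(B)$. Then
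$$\lim_j\ \sup_{b\in B,\ \|b\|\leq1}\|\theta_j(b)-b\|_2=0.$$
\end{theorem}
\begin{proof}
Let $c$ be the separation constant. For $r>0$, take a maximal $cr/3$-separated subset of $X$, and assign each point of $X$ to a nearest point of it. This gives a finite Borel partition $\mathcal Q_r$ whose cells have diameter less than $cr$. Since $X$ is doubling, there is $D$, independent of $r$, such that every closed ball of radius $r$ meets at most $D$ cells.

Let $\beta\in(0,1/3)$ be so small that $\nu(U\times U)\leq c\beta/2$ whenever $m(U)\leq3\beta$. By expansion, all small $\beta$ qualify. Let $\theta$ be one of the $\theta_j$, with $\kappa$, $\Prob$ and $\varepsilon$ as above. We claim that
\begin{equation}\label{Claim}
\kappa\{x\neq x'\}>\beta\quad\Longrightarrow\quad\varepsilon^2\geq\frac{c^3\beta^3}{1024D^2}.
\end{equation}
This proves the theorem. Indeed, choosing first $\delta$ small and then $j$ large makes $\varepsilon$ smaller than this bound, and \eqref{Displacement} then gives $\|\theta_j(b)-b\|_2^2\leq4\beta$ on the unit ball of $B$.

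Suppose that $\kappa\{x\neq x'\}>\beta$. There is $r>0$ with
$$\kappa\{d(x,x')\geq r\}\geq\beta\geq\kappa\{d(x,x')>r\}.$$
Write $V_y$ for the closed ball of radius $r$ around $y$, and let $G=\{y:\kappa_y(V_y)\geq1/2\}$. Then $m(X\setminus G)\leq2\beta$.

We first bound from below the probability of the event
$$\mathcal E=\{y\in G\ \text{ and }\ d(y,\supp\nu_{x'})\geq cr\}.$$
Given $x,x'$ with $d(x,x')\geq r$, its probability is at least $c-\nu_x(X\setminus G)$. Choose a function $f$ with $0\leq f(x)\leq\kappa_x\{x':d(x,x')\geq r\}$ and $\int f\,dm=\beta$. Let $U$ be a set of measure $\beta$ on which $x\mapsto\nu_x(X\setminus G)$ takes its largest values. Then
\begin{equation}\label{Event}
\Prob(\mathcal E)\geq\int f(x)\big(c-\nu_x(X\setminus G)\big)\,dm(x)\geq c\beta-\nu(U\times(X\setminus G))\geq c\beta/2,
\end{equation}
because $U\cup(X\setminus G)$ has measure at most $3\beta$. For the partition $\mathcal Q_r$ we have $\nu_{x'}(Q(y))=0$ on $\mathcal E$.

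Next we show that few points of $G$ are unlikely to stay in their cell. For $\lambda>0$ let $Z=\{y\in G:\kappa_y(Q(y))<\lambda\}$. The operator $\Theta=E_B\circ\theta|_B$ is a positive contraction, so $\Theta^2\leq\Theta$ and $\kappa$ is flip invariant. By the Cauchy--Schwarz inequality,
\begin{align*}
\lambda\,m(Z)&\geq\sum_{Q\in\mathcal Q_r}\langle\Theta1_{Z\cap Q},1_{Z\cap Q}\rangle\geq\sum_{Q\in\mathcal Q_r}\|\Theta1_{Z\cap Q}\|_2^2\geq\int\sum_{Q\in\mathcal Q_r}\kappa_y(Z\cap Q\cap V_y)^2\,dm(y)\\
&\geq\frac1D\Big(\int\kappa_y(Z\cap V_y)\,dm(y)\Big)^2=\frac1D\Big(\int_Z\kappa_z(V_z)\,dm(z)\Big)^2\geq\frac{m(Z)^2}{4D}.
\end{align*}
Take $\lambda=c\beta/(16D)$, so that $m(Z)\leq c\beta/4$. Since $y$ has law $m$ under $\Prob$, \eqref{Event} gives $\Prob(\mathcal E\cap\{y\notin Z\})\geq c\beta/4$. Corollary \ref{Forbidden} now yields $\varepsilon^2\geq\lambda^2c\beta/4$, which is \eqref{Claim}.
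\end{proof}

\begin{remark}
Positivity cannot be omitted. For spherical means on a round sphere, small rotations induce automorphisms of $\Gamma(B,K_\nu)$ that tend to the identity, but not uniformly on the unit ball of $B$.
\end{remark}

\begin{corollary}\label{Locate}
Assume that $(\nu_x)$ is separated and expanding. Let $M$ be a II$_1$ factor and $A\subset M$ an amenable subalgebra, and suppose that $N=qMq$ for a projection $q\in A$.
\begin{enumerate}
\item If $M=\Gamma(A,H)$ for some symmetric bimodule $H$, then $Bp\prec_MA$ for every non-zero projection $p\in B$.
\item If $M=P_1*_AP_2$, then $B\prec_MP_1$ or $B\prec_MP_2$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The rotation of $H\oplus H$ by the angle $t$ induces Popa's malleable deformation $\alpha_t$ of $\widetilde M=\Gamma(A,H\oplus H)=M*_AM$. It fixes $A$, hence $q$, and tends pointwise to the identity as $t\to0$. The map $E_M\circ\alpha_t$ acts on $H^{\otimes_Ak}$ as $\cos^kt$, so its compression to $L^2(B)$ is positive for $|t|\leq\pi/2$. By Lemma \ref{ApproxFree} and Theorem \ref{Uniform}, $\alpha_t\to\mathrm{id}$ uniformly on the unit ball of $B$.

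Take $t\in(0,\pi/2)$ with $\|\alpha_t(u)-u\|_2\leq\|p\|_2/2$ for all unitaries $u$ of $Bp$. The element $z$ of least $2$-norm in the closed convex hull of the $u\alpha_t(u)^*$ is non-zero, and $bz=z\alpha_t(b)$ for all $b\in Bp$. Thus $\alpha_t(Bp)\prec_{\widetilde M}M$. By \cite[Lemma 4.3]{KV19}, any subalgebra $P$ of a corner of $M$ with $\alpha_t(P)\prec_{\widetilde M}M$ for some $t\in(0,\pi/2)$ satisfies $P\prec_MA$.

(2) Use the deformation $\alpha_t$ of $M*_A(A\mathbin{\bar\otimes}L(\F_2))$ from \cite{IPP08}. It fixes $A$, and $E_M\circ\alpha_t$ multiplies reduced words of length $k$ by $(\sin(\pi t)/\pi t)^{2k}\geq0$. As in (1), it converges uniformly on the unit ball of $B$. By \cite[Section 3]{IPP08}, a subalgebra on whose unit ball it converges uniformly intertwines into $P_1$ or $P_2$.
\end{proof}

\subsection{Embeddings that preserve the base are linear}
We need one lemma on bimodules and one on measures.

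\begin{lemma}\label{RowColumn}
Let $N=\Gamma(B,K)$, let $A$ be abelian and let $\mathcal H$ be an $N$-$A$ bimodule. There is a $B$-$A$ bimodular contraction $\Lambda:K\otimes_B\mathcal H\to\mathcal H$ such that, for all bounded $\xi\in K$ and all $u,v\in\mathcal H$,
$$\langle S(\xi)u,v\rangle=\langle\Lambda(\xi\otimes u),v\rangle+\langle u,\Lambda(J\xi\otimes v)\rangle.$$
\end{lemma}
\begin{proof}
On $L^2(N)\otimes\ell^2$ the formula holds for the isometry $\xi\otimes u\mapsto(\ell(\xi)\otimes1)u$. As a left $N$-module, $\mathcal H$ embeds in $L^2(N)\otimes\ell^2$. Compression gives a left $B$-linear contraction $\Lambda_0$ satisfying the formula on $\mathcal H$. If $\rho$ denotes the right action and $a\in A$ is unitary, then $\rho(a)^*\Lambda_0(1\otimes\rho(a))$ has the same properties. Average these operators with an invariant mean on the unitary group of $A$.
\end{proof}

\begin{lemma}\label{Singular}
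Let $(\nu_x)$ be a kernel as in Definition \ref{DefThin}(3). Let $Z$ be a standard probability space and $\lambda=\int\alpha_z\otimes\delta_z\otimes\beta_z\,dz$ a finite measure on $X\times Z\times X$, with $\alpha_z$ and $\beta_z$ finite and $\alpha_z$ atomless. Then $\lambda$ is singular to every measure of the form $\rho(dx,dz)\,\nu_x(dy)$.
\end{lemma}
\begin{proof}
Fix $z$ and let $C_z$ be the set of $x$ for which $\nu_x$ is not singular to $\beta_z$. Choose a maximal subset of $C_z$ whose measures $\nu_x$ are pairwise singular. It is countable, because the measures $\nu_x\wedge\beta_z$ are non-zero, pairwise singular and dominated by $\beta_z$. By maximality and thinness, $C_z$ is countable too. So $\alpha_z(C_z)=0$.

Choose densities $d\beta_z/d(\beta_z+\nu_x)$ that are jointly Borel in $(x,z,y)$. Consider the Borel set of $(x,z,y)$ such that $x\notin C_z$ and this density is positive at $y$. It carries $\lambda$, and each of its sections at $(x,z)$ is $\nu_x$-null.
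\end{proof}

\begin{theorem}\label{Linear}
Let $A$ and $B$ be abelian, $K$ a thin symmetric $B$-bimodule, $H$ an atomless symmetric $A$-bimodule, and $M=\Gamma(A,H)$. Let $e\in A$ be a projection, and let $\Gamma(B,K)\subset eMe$ be a unital embedding under which $B=Ae$. Then there is a $B$-bimodular map $T:K\to eHe$, commuting with $J$ and preserving the $B$-valued inner products, such that $S_K(\xi)=S_H(T\xi)$ for all bounded $\xi\in K$.
\end{theorem}
\begin{proof}
Write $A=L^\infty(Z)$ and $B=L^\infty(X)$, with $X\subset Z$. Let $(\nu_x)$ be a kernel of $K$ as in Definition \ref{DefThin}(3). Fix a bounded $\xi\in K$, put $Y=S_K(\xi)\in eMe$, and expand $Y\Omega=\sum_k\xi_k$ in $L^2(M)$, with $\xi_k\in eH^{\otimes_Ak}e$. We have $\xi_0=E_B(Y)=0$. Each $\mu_{\xi_k}$ is dominated by $\mu_{Y\Omega}$, so $\mu_{\xi_k}\ll\nu$. We show that $\xi_k=0$ for $k\geq2$.

Let $\zeta=e\zeta\in H$ be bounded, and let $\omega=\omega e$ be an elementary tensor of $k-1$ bounded vectors of $H$. For $a,c\in B$ and $b\in A$, put $U=S_H(a\zeta b)$ and let $W\in M$ satisfy $W\Omega=\omega c$. We compute $\tau(Y^*UW)$ in two ways. The Fock structure of $M$ gives
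$$\tau(Y^*UW)=\langle a\zeta b\otimes\omega c,\xi_k\rangle+\langle\omega c,J(a\zeta b)\otimes\xi_{k-2}\rangle.$$
By traciality, $\tau(Y^*UW)=\langle S_K(J\xi)\,a\zeta b,\,c^*J\omega\rangle$, to which we apply Lemma \ref{RowColumn} with $\mathcal H=eL^2(M)$. Comparing the two results and using that $\Lambda$ is bimodular, we find
\begin{equation}\label{Four}
\begin{split}
\langle a\zeta b\otimes\omega c,\xi_k\rangle={}&\langle c(J\xi)a\otimes\zeta b,\Lambda^*J\omega\rangle-\langle\omega,b^*(J\zeta)a^*\otimes\xi_{k-2}c^*\rangle\\
&+\langle\Lambda^*\zeta,a^*\xi c^*\otimes(J\omega)b^*\rangle.
\end{split}
\end{equation}

Each of these four terms is the integral of $a(x)b(z)c(y)$ against a complex measure on $X\times Z\times X$. That measure is absolutely continuous with respect to the spectral measure \eqref{Three} of the tensor on which $a,b,c$ act. Thus \eqref{Four} is an equality of measures $\gamma_0=\gamma_1-\gamma_2+\gamma_3$.

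We have $\gamma_0\ll\int\alpha_z\otimes\delta_z\otimes\beta_z\,dz$, the spectral measure of $\zeta\otimes\omega$. Both $\alpha_z$ and $\beta_z$ are atomless, since $H$ and its tensor powers are symmetric and atomless. In $J\xi\otimes\zeta$ and in $J\zeta\otimes\xi_{k-2}$ the middle variable is $x$. So $\gamma_1$ and $\gamma_2$ are absolutely continuous with respect to measures of the form $\rho(dx,dz)\nu_x(dy)$. In $\xi\otimes J\omega$ the middle variable is $y$, so $\gamma_3$ is absolutely continuous with respect to a measure $\rho'(dy,dz)\nu_y(dx)$.

By Lemma \ref{Singular}, $\gamma_0$ is singular to $\gamma_1$ and $\gamma_2$. By the same lemma with $x$ and $y$ exchanged, it is singular to $\gamma_3$. Hence $\gamma_0=0$, and $\langle\zeta\otimes\omega,\xi_k\rangle=0$. These tensors are total in $eH^{\otimes_Ak}e$, so $\xi_k=0$.

Put $T\xi=Y\Omega\in eHe$. This vector is bounded, and $Y=S_H(T\xi)$ because $\Omega$ is separating. The stated properties of $T$ hold because the embedding is a $*$-homomorphism and $E_A$ restricts to $E_B$.
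\end{proof}

\section{Superrigidity relative to covariance maps}

\subsection{The classification theorem}

\begin{theorem}\label{Main}
Let $K$ be an ergodic thin symmetric bimodule over $B=L^\infty(X,m)$. Assume that $K=K_\nu\oplus K'$, where $(\nu_x)$ is a separated and expanding Markov kernel and $K'$ may be zero. Let $H$ be any ergodic atomless symmetric bimodule over any abelian algebra $A$.
\begin{enumerate}
\item If $\Gamma(B,K)\simeq\Gamma(A,H)^t$ for some $t>0$, then $t=1$.
\item Every isomorphism $\Gamma(B,K)\to\Gamma(A,H)$ is of the form $\Ad(v)\circ\Gamma(\Delta,T)$, for a unitary $v$ and an isomorphism $(\Delta,T):(B,K)\to(A,H)$.
\end{enumerate}
In particular $\Gamma(B,K)$ has trivial fundamental group. Its outer automorphism group is the quotient of $\operatorname{Aut}(B,K)$ by the automorphisms $\xi\mapsto u\xi u^*$, where $u\in B$ is unitary.
\end{theorem}
\begin{proof}
Put $N=\Gamma(B,K)$, take an integer $n\geq t$, and let
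$$M=M_n(\mathbb C)\otimes\Gamma(A,H)=\Gamma(M_n(\mathbb C)\otimes A,\,M_n(\mathbb C)\otimes H).$$
We identify $\Gamma(A,H)$ with the corner of $M$ given by $e_{11}\otimes1$. By Lemma \ref{Masa}, $A$ is maximal abelian in a II$_1$ factor, hence diffuse. So we may write $N=qMq$ with $q\in M_n(\mathbb C)\otimes A$. By Corollary \ref{Locate}(1), $Bp\prec_MM_n(\mathbb C)\otimes A$, and hence $Bp\prec_MA$, for every non-zero projection $p\in B$.

We use Popa's theorem \cite[Theorem A.1]{Po06a} (see also \cite[Appendix C]{Va07}). If $P$ and $Q$ are maximal abelian in corners of $M$ and $P\prec_MQ$, there is a non-zero partial isometry $v$ with $v^*v\in P$, $vv^*\in Q$ and $vPv^*=Qvv^*$. By maximality we obtain partial isometries $v_j$ such that the projections $v_j^*v_j\in B$ form a partition of $q$, $e_j=v_jv_j^*\in A$ and $v_jBv_j^*=Ae_j$.

For $i\neq j$, the partial isometry $v_i^*v_j\in N$ satisfies the conditions of Lemma \ref{Masa}, so it lies in $B$. Its supports are orthogonal, so it vanishes. Thus the $e_j$ are orthogonal. With $v=\sum v_j$ and $e=\sum e_j$, the map $\Ad(v)$ identifies $N$ with $e\Gamma(A,H)e$ and $B$ with $Ae$, and $t=\tau(e)$.

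Theorem \ref{Linear} now gives $T:K\to eHe$. As the embedding is onto, the Fock space of $TK$ is all of $\bigoplus_keH^{\otimes_Ak}e$. In degree one this says $TK=eHe$. In degree two it says $eH(1-e)\otimes_A(1-e)He=0$. For a bounded $\zeta\neq0$ we have $\zeta\otimes J\zeta\neq0$, by \eqref{Three}. Hence $eH(1-e)=0$ and, by symmetry, $(1-e)He=0$. So $e$ is central, $e=1$ and $t=1$. This proves (1), and the case $n=1$, $q=1$ proves (2).

Finally, by Lemma \ref{Masa}, an inner automorphism that preserves $B$ is implemented by a unitary of $B$.
\end{proof}

\subsection{Spherical means}
Let $X$ be a closed connected Riemannian manifold of dimension at least $2$, with normalized volume $m$ and injectivity radius $\inj(X)$. For $0<r<\inj(X)/3$, let $\nu^r_x$ be the law of $\exp_x(rv)$, where $v$ is uniform on the unit sphere of $T_xX$. Its support is the metric sphere $\mathcal S(x,r)$. The Liouville measure is invariant under the geodesic flow and under $v\mapsto-v$, so $(\nu^r_x)$ is a Markov kernel. We write $\eta_r$ for its covariance map and $K_r$ for its bimodule.

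\begin{lemma}\label{Spheres}
Let $0<r,r'<\inj(X)/3$.
\begin{enumerate}
\item $\nu_x^r(\mathcal S(x',r'))=0$ unless $(x,r)=(x',r')$.
\item The kernel $(\nu^r_x)$ is separated.
\item The map $\eta_r$ is compact on $L^2(X,m)$. The spectral measure class of $K_r\otimes_BK_r$ is that of $m\otimes m$ restricted to $\{d<2r\}$. In particular $K_r$ is ergodic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The points where the two spheres meet transversally form a null subset of $\mathcal S(x,r)$. If they are tangent at $\exp_x(rv)$, the Gauss lemma gives $x'=\exp_x((r\pm r')v)$. Unless $(x,r)=(x',r')$, this holds for at most two unit vectors $v$.

(2) For $x\neq x'$ and $y\in\mathcal S(x,r)$ put $f(y)=|d(y,x')-r|/d(x,x')$. Then $0\leq f\leq1$ and $d(y,\mathcal S(x',r))\geq f(y)\,d(x,x')$. The integral $\int f\,d\nu^r_x$ is continuous in $(x,x')$ off the diagonal, and positive by (1). As $d(x,x')\to0$, the first variation formula shows that it tends uniformly to the mean of $|\langle u,v\rangle|$ over unit vectors $v$, for a fixed unit vector $u$. By compactness it is bounded below by some $2c>0$. Hence $\nu_x^r\{f\geq c\}\geq c$.

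(3) The measure $\int\nu^r_y\otimes\nu^r_y\,dm(y)$ represents both the operator $\eta_r^2$ and the spectral class of $K_r\otimes_BK_r$. It is the law of $(x,z)=(\exp_y(ru),\exp_y(rv))$, where $y$ has law $m$ and $u,v$ are independent uniform unit vectors at $y$. The map $(y,u,v)\mapsto(x,z)$ is a submersion where $u\neq\pm v$, since the gradients at $y$ of $d(x,\cdot)$ and $d(z,\cdot)$ are then independent.

The image of this open set lies in $\{0<d<2r\}$. Conversely, let $z=\exp_x(tw)$ with $\|w\|=1$ and $0<t<2r$. On the connected sphere $\mathcal S(x,r)$ the function $d(\cdot,z)$ takes the values $|r-t|<r$ and $r+t>r$, hence also the value $r$. At such a point $y$ we have $u\neq\pm v$. So the image is exactly $\{0<d<2r\}$, which identifies the measure class. Ergodicity follows because $X$ is connected.

The region $|\langle u,v\rangle|\leq1-\epsilon$ is compact, so it contributes a bounded density, and hence a Hilbert--Schmidt part of $\eta_r^2$. The remaining part has both marginals equal to $o(1)\,m$ as $\epsilon\to0$, and so has norm $o(1)$. Thus $\eta_r^2$ is compact, and so is the self-adjoint operator $\eta_r$.
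\end{proof}

For $1\leq n\leq\infty$ let $N(X,r,n)=\Gamma(L^\infty(X),K_r^{\oplus n})$. This is the factor generated by $L^\infty(X)$ and $n$ semicircular variables of covariance $\eta_r$, free with amalgamation. We also fix an enumeration $(r_j)_{j\geq1}$ of the positive rationals, and put
$$K_X=\bigoplus_{j:\ 3r_j<\inj(X)}K_{r_j}^{\oplus j},\qquad N(X)=\Gamma(L^\infty(X),K_X).$$

\begin{theorem}\label{Manifolds}
The algebras $N(X,r,n)$ and $N(X)$ are strongly solid II$_1$ factors to which Theorem \ref{Main} applies. In particular they have trivial fundamental group. Moreover:
\begin{enumerate}
\item $N(X,r,n)\simeq N(X,r',n')^t$ if and only if $t=1$, $r=r'$ and $n=n'$;
\item $N(X)\simeq N(X')^t$ if and only if $t=1$ and $X$ is isometric to $X'$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma \ref{Spheres} gives the hypotheses of Theorem \ref{Main}, and shows that the bimodules are mixing. By \cite[Corollary 4.2]{KV19}, $\Gamma(B,K)$ is strongly solid when $B$ is amenable and $K$ is mixing.

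In (1) and (2) only the ``only if'' parts need proof. Theorem \ref{Main} gives $t=1$ and a measure preserving isomorphism $\Delta$ of the base spaces that carries one bimodule onto the other. In case (1), $n$ is the spectral multiplicity of the bimodule over $X\times X$. By Lemma \ref{Spheres}(3), the number $(m\otimes m)\{d<2r\}$ is preserved as well, and it is strictly increasing in $r$.

In case (2), $K_{r_j}^{\oplus j}$ is the part of $K_X$ of multiplicity $j$. So the same indices $j$ occur for $X$ and $X'$, and $\Delta$ preserves the spectral class of each $K_{r_j}$, hence that of its tensor square. By Lemma \ref{Spheres}(3), it preserves each set $\{d<2r_j\}$ up to a null set. With $\rho=2\inj(X)/3$, this means that
\begin{equation}\label{Metric}
\min(d(x,z),\rho)=\min(d'(\Delta x,\Delta z),\rho)\qquad\text{for almost all }(x,z).
\end{equation}
The map $x\mapsto\min(d(x,\cdot),\rho)$ embeds $X$ homeomorphically into $L^2(X,m)$, and likewise for $X'$. By \eqref{Metric}, the unitary induced by $\Delta$ carries the image of $m$ to the image of $m'$, and hence the support of one onto the support of the other. Thus $\Delta$ agrees almost everywhere with a homeomorphism, for which \eqref{Metric} holds everywhere. This homeomorphism preserves lengths of curves, so it is an isometry.
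\end{proof}

\subsection{Free Bogoljubov crossed products and graphs}
Let $\mu$ be a symmetric atomless probability measure on $\T=\mathbb R/\Z$, and $\nu_x=\delta_x*\mu$. Then $M(\mu,n)=\Gamma(L^\infty(\T),K_\nu^{\oplus n})$ is the free Bogoljubov crossed product $L(\F_\infty)\rtimes\Z$ of the orthogonal representation with spectral measure $\mu$ and multiplicity $n$; see \cite[Section 3]{KV19}. If $\hat\mu$ vanishes at infinity, this factor is strongly solid and has the Haagerup property and the complete metric approximation property \cite{HS11}.

We say that $\mu$ is \emph{regular of dimension} $\gamma$ if there is $C\geq1$ with $C^{-1}t^\gamma\leq\mu((e-t,e+t))\leq Ct^\gamma$ for all $e\in\supp\mu$ and $0<t\leq1$.

\begin{corollary}\label{Bogoljubov}
Let $\mu$ be symmetric, supported in $[-1/8,1/8]$ and regular of dimension $\gamma\in(0,1)$, and assume that $\hat\mu$ vanishes at infinity. Then Theorem \ref{Main} applies to $M(\mu,n)$. In particular these factors have trivial fundamental group, and no two of them with distinct $n\in\{1,2,\dots,\infty\}$ are stably isomorphic.
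\end{corollary}

An example is the law of $\frac18\sum_{k\geq1}\pm(2/5)^k$ with independent fair signs. Its Fourier transform vanishes at infinity because $5/2$ is not a Pisot number \cite{Sa43}.

\begin{proof}
Convolution by $\mu$ is compact, so the kernel is expanding. It is ergodic because $\mu$ is atomless. Let $E=\supp\mu$, let $w$ be real with $0<t=|w|\leq1/2$, and compute in $\mathbb R$.

Call $e_0,\dots,e_l\in E$ a $w$-chain of length $l\geq1$ if $|e_{j+1}-e_j-w|<t/2$ for all $j$. The intervals of radius $t/4$ around its points are disjoint and lie within $2lt$ of $e_0$. So $l\,C^{-1}(t/4)^\gamma\leq C(2lt)^\gamma$. As $\gamma<1$, all chains have length less than some integer $l_0$ independent of $w$.

Extending a chain as far as possible, we find within $2l_0t$ of any $e_0\in E$ a point $e^*\in E$ with $d(e^*+w,E)\geq t/2$. Every $e$ within $t/4$ of $e^*$ satisfies $d(e+w,E)\geq t/4$. Let $e_0$ range over a maximal $6l_0t$-separated subset of $E$, which has at least $C^{-1}(6l_0t)^{-\gamma}$ points. The resulting intervals are disjoint, so
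$$\mu\{e:d(e+w,E)\geq t/4\}\geq C^{-2}(24l_0)^{-\gamma}.$$
The same bound holds in $\T$, since $E+w$ is at distance at least $1/4$ from the other integer translates of $E$. Thus the kernel is separated.

For thinness, suppose that $f_w=\mu\wedge(\delta_w*\mu)$ is non-zero for uncountably many $w$. Both $f_w$ and $f'_w=\delta_{-w}*f_w$ lie in the separable space $L^1(\mu)$. So there are such a $w$ and $w_k\neq w$ with $w_k\to w$, $f_{w_k}\to f_w$ and $f'_{w_k}\to f'_w$. With $h_k=w_k-w$ we get
$$\|\delta_{h_k}*f_w-f_w\|\leq\|f'_w-f'_{w_k}\|+\|f_{w_k}-f_w\|\to0.$$
Since $f_w$ is carried by $E$, the set $\bigcap_{j=0}^{l_0}(E-jh_k)$ is non-empty for large $k$. This gives an $h_k$-chain of length $l_0$, which is impossible. So Theorem \ref{Main} applies, and $n$ is again the spectral multiplicity.
\end{proof}

Our last example has a covariance map that is not compact.

\begin{example}
Take a finite, connected, non-bipartite, $k$-regular graph in which distinct vertices have distinct sets of neighbours, for instance a triangle. Let $V$ be its vertex set. Give $X=V^{\mathbb N}$ the uniform product measure and the distance $2^{-j}$, where $j$ is the first coordinate at which two points differ. Let $\nu_x$ choose a uniform neighbour of each coordinate of $x$, independently.

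If $x_j\neq x'_j$, then with $\nu_x$-probability at least $1/k$ the coordinate $y_j$ is not adjacent to $x'_j$. So the kernel is separated, and $\nu_x$ is singular to $\nu_{x'}$ unless $x$ and $x'$ differ in only finitely many coordinates. Hence $K_\nu$ is thin. The Markov operator of the graph has norm less than $1$ on functions of mean zero, so $K_\nu$ is ergodic. For the same reason it is a contraction from $L^p$ to $L^2$ for some $p<2$, and this passes to tensor powers \cite{AG76}. Thus $\nu(U\times U)\leq m(U)^{1/2+1/p}$ and the kernel is expanding. Theorem \ref{Main} therefore applies to $\Gamma(L^\infty(X),K_\nu^{\oplus n})$ for every $n$.
\end{example}

\begin{thebibliography}{OAI26}

\bibitem[AG76]{AG76} R.~Ahlswede and P.~G\'acs, \emph{Spreading of sets in product spaces and hypercontraction of the Markov operator}, Ann. Probab. \textbf{4} (1976), 925--939.

\bibitem[BDJ08]{BDJ08} N.~Brown, K.~Dykema and K.~Jung, \emph{Free entropy dimension in amalgamated free products}, Proc. London Math. Soc. \textbf{97} (2008), 339--367.

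\bibitem[C76]{C76} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem[Dab15]{Dab15} Y.~Dabrowski, \emph{Analytic functions relative to a covariance map $\eta$: I. Generalized Haagerup products and analytic relations}, arXiv preprint, March 2015.

\bibitem[DGS21]{DGS21} Y.~Dabrowski, A.~Guionnet and D.~Shlyakhtenko, \emph{Free transport for convex potentials}, New Zealand J. Math. \textbf{52} (2021), 259--359.

\bibitem[GS14]{GS14} A.~Guionnet and D.~Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. \textbf{197} (2014), 613--661.

\bibitem[HP93]{HP93} U.~Haagerup and G.~Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. \textbf{71} (1993), 889--925.

\bibitem[Ha18]{Ha18} B.~Hayes, \emph{1-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018), 57--137.

\bibitem[HS11]{HS11} C.~Houdayer and D.~Shlyakhtenko, \emph{Strongly solid II$_1$ factors with an exotic MASA}, Int. Math. Res. Not. (2011), 1352--1380.

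\bibitem[HSV19]{HSV19} C.~Houdayer, D.~Shlyakhtenko and S.~Vaes, \emph{Classification of a family of non almost periodic free Araki--Woods factors}, J. Eur. Math. Soc. \textbf{21} (2019), 3113--3142.

\bibitem[IPP08]{IPP08} A.~Ioana, J.~Peterson and S.~Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. \textbf{200} (2008), 85--153.

\bibitem[KS20]{KS20} J.~Keneda and D.~Shlyakhtenko, \emph{Cocycle conjugacy of free Bogoljubov actions of $\mathbb R$}, arXiv:2006.00351.

\bibitem[KV19]{KV19} A.~S.~Krogager and S.~Vaes, \emph{Thin II$_1$ factors with no Cartan subalgebras}, Kyoto J. Math. \textbf{59} (2019), 815--867; numbering as in arXiv:1611.02138.

\bibitem[MR17]{MR17} T.~Mei and \'E.~Ricard, \emph{Free Hilbert transforms}, Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem[OAI26]{OAI26} OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 2026, github.com/openai/math.

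\bibitem[Po06a]{Po06a} S.~Popa, \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. \textbf{163} (2006), 809--899.

\bibitem[Po06b]{Po06b} S.~Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. \textbf{165} (2006), 369--408.

\bibitem[Ra14]{Ra14} S.~Raum, \emph{On the classification of free Bogoljubov crossed product von Neumann algebras by the integers}, Groups Geom. Dyn. \textbf{8} (2014), 1207--1245.

\bibitem[Sa43]{Sa43} R.~Salem, \emph{Sets of uniqueness and sets of multiplicity}, Trans. Amer. Math. Soc. \textbf{54} (1943), 218--228.

\bibitem[Shl99]{S99} D.~Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. \textbf{166} (1999), 1--47.

\bibitem[Sp98]{Sp98} R.~Speicher, \emph{Combinatorial theory of the free product with amalgamation and operator-valued free probability theory}, Mem. Amer. Math. Soc. \textbf{132} (1998), no.~627.

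\bibitem[Va07]{Va07} S.~Vaes, \emph{Rigidity results for Bernoulli actions and their von Neumann algebras (after Sorin Popa)}, Ast\'erisque \textbf{311} (2007), 237--294.

\bibitem[Voi90]{Vo90} D.~Voiculescu, \emph{Circular and semicircular systems and free product factors}, Progr. Math. \textbf{92}, Birkh\"auser, 1990, 45--60.

\end{thebibliography}
\end{document}
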